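\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\R}{\mathbb R}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Quasi-Local Positivity with Conformal References}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Wang-Yau energy from isometric to conformal embeddings into Minkowski space, and prove nonnegativity and rigidity under the dominant energy condition. Admissibility is one intrinsic inequality on the reference, which can be met on every sphere regardless of its Gauss curvature. The proof uses only the compact region and its boundary. As a consequence the Brown-York, Liu-Yau, and Wang-Yau positivity theorems follow with no extension and no appeal to the positive mass theorem, which answers a question of Schoen. We also show that every critical point of the normalized energy is a global minimizer.
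\end{abstract}
\maketitle

\section{Introduction}

The problem of assigning an energy to a bounded region of spacetime heads Penrose's 1982 list \cite{Penrose}. The Hamiltonian definitions of Brown-York \cite{BY}, Liu-Yau \cite{LY}, and Wang-Yau \cite{WY} compare the boundary of the region with an isometric copy in flat space. Their positivity rests on the method of Shi-Tam \cite{ST}, in which an asymptotically flat end is attached and the positive mass theorem is applied. Schoen asked for a \emph{quasi-local} proof, meaning one that uses only the region itself; see \cite{AKY,MY}.

Several advances have been made. Alaee-Khuri-Yau \cite{AKY} gave a quasi-local proof for a different energy, measured by null observers. Spinorial variants with quasi-local proofs are due to Hijazi-Montiel \cite{HM}, Hijazi-Montiel-Raulot \cite{HMR}, and Lott \cite{Lott}. Montiel \cite{Montiel} proposed an argument for the Brown-York mass itself. Mondal-Yau \cite{MY} explain the obstruction to that argument, treat data near Euclidean domains, and record the general problem as open. The recent positivity theorems of Chow \cite{Chow} again attach an exterior. Here we answer Schoen's question by proving a more general inequality, in which the reference need only be conformal to the surface. All manifolds are smooth, connected, and oriented.

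Let $(\Sigma,\sigma)$ be a spacelike 2-sphere in a 4-dimensional spacetime, with outward pointing spacelike mean curvature vector $\vec H$. For an orthonormal normal frame with $e_3$ outward and $e_4$ future directed, set
\[
H=\dv_\sigma e_3,\qquad P=\dv_\sigma e_4,\qquad \alpha=\langle\nabla e_3,e_4\rangle .
\]
Then $\vec H=He_3-Pe_4$ and $H>|P|$. Given smooth functions $V>0$ and $\tau$, the \emph{Hamiltonian} is
\begin{equation}\label{ham}
\cH=\min_{\{e_3,e_4\}}\int_\Sigma\Big(\sqrt{V^2+|\nabla\tau|^2}\,H-\alpha(\nabla\tau)\Big)dA_\sigma .
\end{equation}
For $V=1$ this is the Hamiltonian of \cite{WY}, and that of \cite{AKY} is the limit through constants $V\to0$. Put $\gamma=V^2\sigma$. The pair $(V,\tau)$ will be called \emph{admissible} if
\begin{equation}\label{adm}
\Xi(\gamma,\tau):=K_\gamma-\frac{|\mathring\nabla_\gamma^2\tau|_\gamma^2}{2(1+|\nabla\tau|_\gamma^2)}>0,
\end{equation}
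where $K$ is Gauss curvature and the ring denotes the trace-free part. In this case $\hat\gamma=\gamma+d\tau^2$ has positive curvature, so it has a convex isometric embedding $\hat X_0$ into $\R^3$ \cite{Nirenberg}. The map $X_0=(\tau,\hat X_0)$ is a conformal embedding of $\Sigma$ into $\R^{3,1}$. Let $\cH_0$ be the total mean curvature of $\hat X_0$, and define
\begin{equation}\label{energy}
E(\Sigma,V,\tau)=\frac{\cH_0-\cH}{8\pi},\qquad
\mathrm{mass}(\Sigma)=\inf\Big\{E(\Sigma,V,\tau):\int_\Sigma\log V\,dA_\sigma=0\Big\},
\end{equation}
where the infimum is over admissible pairs. A normalization is needed because $E$ is homogeneous of degree one in $(V,\tau)$. The Wang-Yau energy is $E(\Sigma,1,\tau)$.

\begin{theorem}\label{thm1}
Let $\Sigma$ be a spacelike 2-sphere with outward pointing spacelike mean curvature vector, which bounds a compact initial data set $(\Omega,g,k)$ satisfying the dominant energy condition. The following hold for every admissible pair $(V,\tau)$.
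\begin{enumerate}
\item $E(\Sigma,V,\tau)\ge0$. In particular $\mathrm{mass}(\Sigma)\geq 0$.
\item $E(\Sigma,V,\tau)=0$ if and only if $V$ is constant and $(\Omega,g,k)$ embeds as a spacelike hypersurface of $\R^{3,1}$ with time function $\tau/V$ on $\Sigma$.
\end{enumerate}
\end{theorem}

For any $\sigma$ and $\tau$, condition \eqref{adm} holds when $\gamma$ is a large round metric. Thus the mass is defined with no hypothesis on the curvature of $\sigma$. There is also no hypothesis on Jang's equation or on the topology of $\Omega$.

\begin{corollary}\label{cor}
The nonnegativity of the Brown-York mass \cite{ST}, the Liu-Yau mass \cite{LY}, and the Wang-Yau energy \cite{WY} of a sphere bounding a 3-dimensional region has a quasi-local proof, under the original hypotheses of those theorems.
\end{corollary}

\begin{remark}
When $\tau$ is nonconstant, \eqref{adm} is in general stronger than $K_{\hat\gamma}>0$. We do not know whether Theorem \ref{thm1} holds under the weaker condition. Corollary \ref{cor} is unaffected, since it uses only the case $\tau=0$.
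\end{remark}

The conformal freedom also simplifies the problem of choosing the best reference.

\begin{theorem}\label{thm2}
Let $\Sigma$ be as in Theorem \ref{thm1}. An admissible critical point of $E$ under the normalization in \eqref{energy} attains the mass. If the mass is positive, it is the only minimizer up to adding a constant to $\tau$.
\end{theorem}

Spinorial arguments naturally produce a mean curvature integral weighted by $|\psi|^2$, and the difficulty has been to prescribe this weight. We do so by maximizing $\cH$ over all boundary data which obey Witten's inequality. The Euler-Lagrange equations then say that the spinors describe an isometric immersion of $\gamma$. This is an instance of the principle that extremal eigenvalues yield immersions \cite{Ammann,Nadirashvili}. A version of Herglotz's formula \cite{Herglotz} shows that $\cE=\sup\cH-\cH_0$ satisfies $|\cE'|\le C\cE$ along paths of references. Since $\cE$ vanishes for the round sphere, it vanishes identically.

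The paper is arranged as follows. Section \ref{sec2} reduces the problem to the boundary, and Section \ref{sec3} interprets the spinors as surfaces. A maximizing sequence is constructed in Section \ref{sec4}. Nonnegativity and rigidity are proved in Sections \ref{sec5} and \ref{sec6}, and Theorem \ref{thm2} in Section \ref{sec7}.

\section{Derivation of the Boundary Inequality}\label{sec2}

Consider the rank two spinor bundle of $\Omega$, with Hermitian Clifford multiplication satisfying $Z\cdot Z\cdot=|Z|^2$ and $e_1\cdot e_2\cdot=ie_3\cdot$. Let $\nu$ be the outer normal. On $\Sigma$ write $\psi=\psi_++\psi_-$ with $\nu\cdot\psi_\pm=\pm\psi_\pm$. The intrinsic Dirac operator $D=-\nu\cdot e^a\cdot\nabla^\Sigma_a$ is self-adjoint, exchanges the two summands, and is invertible because $\Sigma$ is a sphere.

For a pair $\theta=(\theta_+,\theta_-)$ of bounded measurable functions with positive lower bounds, define the compact operator
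\[
T_\theta=\tfrac12\,\theta_+^{1/2}D^{-1}\theta_-^{1/2}
\]
from negative to positive $L^2$ spinors. Let $\cS$ be the set of pairs with $\|T_\theta\|\le1$, that is,
\begin{equation}\label{star}
\int_\Sigma\theta_+|\psi_+|^2\le4\int_\Sigma\theta_-^{-1}|D\psi_+|^2\qquad\text{for all }\psi_+ .
\end{equation}
This condition survives if $\theta_\pm$ are decreased. It is invariant under the conformal change $(\sigma,\psi,\theta)\mapsto(V^2\sigma,V^{-1/2}\psi,V^{-1}\theta)$, and we always transfer $\theta$ between conformal metrics by this rule.

A boost of the normal frame by a function $f$ sends $(H\pm P,\alpha)$ to $(e^{\pm f}(H\pm P),\alpha-df)$. Hence there is a frame in which $\dv\alpha=0$.

\begin{proposition}\label{witten}
Under the hypotheses of Theorem \ref{thm1}, the null expansions $\theta_\pm=H\pm P$ in a frame with $\dv\alpha=0$ belong to $\cS$.
\end{proposition}

\begin{proof}
The argument is a variant of those in \cite{DM,GHHP,HM}. Let $\overline\nabla_Z=\nabla_Z+\frac12k(Z)\cdot$ and $\mathcal D_k=e^i\cdot\overline\nabla_i$. Witten's identity \cite{Witten} and the dominant energy condition give
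\begin{equation}\label{wit}
\int_\Omega\big(|\overline\nabla\psi|^2-|\mathcal D_k\psi|^2\big)\le Q(\psi):=\int_\Sigma\Big\langle D\psi-\tfrac12(H+P\nu\cdot+\,\alpha\cdot)\psi,\psi\Big\rangle,
\end{equation}
in the frame determined by $\Omega$. The problem $\mathcal D_k\psi=0$ with $\psi_+|_\Sigma$ prescribed is elliptic \cite{BB}. Its adjoint is $\mathcal D_{-k}\psi=0$ with $\psi_-|_\Sigma=0$. For a solution of the latter, \eqref{wit} with $-k$ and $H>|P|$ force $\psi|_\Sigma=0$ and $\overline\nabla\psi=0$, so $\psi=0$. Hence every $\psi_+$ extends to a solution, and this solution has $Q\ge0$.

The substitution $\psi\mapsto e^{i\beta}e^{f\nu\cdot/2}\psi$ changes the coefficients $(H\pm P,\alpha)$ of $Q$ into $(e^{\pm f}(H\pm P),\alpha-df-2*d\beta)$. By the Hodge decomposition we can remove $\alpha$ entirely, so that
\[
Q=\int_\Sigma\Big(2\operatorname{Re}\langle D\psi_+,\psi_-\rangle-\tfrac12\theta_+|\psi_+|^2-\tfrac12\theta_-|\psi_-|^2\Big).
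\]
Maximizing over $\psi_-$ gives \eqref{star}.
\end{proof}

From now on norms, derivatives, and integrals on $\Sigma$ refer to $\gamma$ unless otherwise indicated. Set
\[
N=\sqrt{1+|\nabla\tau|^2},\qquad \delta=\Delta\tau,\qquad \theta_\pm=Ue^{\pm\phi},\qquad m_*=\sqrt{N^2U^2+\delta^2}.
\]
Then \eqref{ham} becomes $\cH(\theta)=\int G(\theta)$, where
\begin{equation}\label{G}
G(\theta)=\min_{f\in\R}\Big(\tfrac N2(\theta_+e^f+\theta_-e^{-f})-f\delta\Big)=m_*-f_*\delta,\qquad f_*=\sinh^{-1}\frac{\delta}{NU}-\phi .
\end{equation}
The function $G$ is concave in $\theta$, and $\theta_\pm\partial_{\theta_\pm}G=\frac12(m_*\pm\delta)$. Part (1) of Theorem \ref{thm1} is thus reduced to a statement on $\Sigma$ alone.

\begin{theorem}\label{bdry}
If $\Xi(\gamma,\tau)>0$, then $\cH(\theta)\le\cH_0$ for all $\theta\in\cS$.
\end{theorem}

A \emph{zero mode} is a solution of $D\psi_\pm=\frac12\theta_\mp\psi_\mp$. Zero modes lie in $W^{1,r}$ for all $r<\infty$, and correspond to the singular value $1$ of $T_\theta$. In a coordinate with $\gamma=e^{2u}|dz|^2$, write $\psi_+=e^{-u/2}p$, $\psi_-=e^{-u/2}q$, and $\vartheta_\pm=e^u\theta_\pm/4$. The equations become
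\begin{equation}\label{dirac}
\db p=\vartheta_-q,\qquad \partial q=-\vartheta_+p .
\end{equation}

\begin{lemma}\label{round}
If $\gamma$ is the unit round metric and $\theta\in\cS$, then $\int\theta_+\int\theta_-\le64\pi^2$. For general $\gamma$, there is a constant $C$ such that every $\theta\in\cS$ satisfies $\int\theta_+\int\theta_-\le C$ and $\int_{B_r}U\le Cr$ on all balls. Moreover
\begin{equation}\label{crude}
\cH(\theta)\le(\max N)\Big(\int\theta_+\int\theta_-\Big)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
In a stereographic coordinate take $q_1=(1+|z|^2)^{-1}$ and $q_2=zq_1$. Let $p_j$ be the Cauchy transform of $\vartheta_-q_j$. Then $zp_1-p_2$ is the constant $b=\frac1{8\pi}\int\theta_-$, so $|p_1|^2+|p_2|^2\ge b^2/(1+|z|^2)$. Adding \eqref{star} for $p_1$ and $p_2$ gives $b^2\int\theta_+\le\int\theta_-$, which is the first claim.

The product bound for general $\gamma$ follows by uniformization. We also get $\int\Gamma U\le8\pi$ whenever $\Gamma^2\gamma$ is unit round, and a M\"obius dilation makes $\Gamma\ge c/r$ on $B_r$. Finally, \eqref{crude} follows by taking $f$ constant in \eqref{G}.
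\end{proof}

\begin{lemma}\label{nonvan}
If $\theta\in\cS$, a nontrivial zero mode vanishes nowhere. In particular the space of zero modes has dimension at most two.
\end{lemma}

\begin{proof}
Suppose $\psi$ vanishes at the origin of a stereographic coordinate $z$. By H\"older continuity $\psi/z\in L^2$, and weakly on $\Sigma$ we have
\[
D(\psi_+/z)=\tfrac12\theta_-\psi_-/z,\qquad D(\psi_-/\bar z)=\tfrac12\theta_+\psi_+/\bar z .
\]
Since $T_\theta$ and $T_\theta^*$ are contractions, $x=\theta_-^{1/2}\psi_-/z$ and $T_\theta x=\theta_+^{1/2}\psi_+/z$ have equal norms. Therefore $T_\theta^*T_\theta x=x$, which says $\partial(q/z)=-\vartheta_+p/z$. Comparison with \eqref{dirac} gives $q=0$, and then $p=0$.
\end{proof}

\section{A Geometric Interpretation of the Zero Modes}\label{sec3}

We need the Weierstrass representation of spacelike surfaces \cite{Bayard,KL} in the following form. Identify $\R^{3,1}$ with the Hermitian $2\times2$ matrices, with quadratic form $-\det$ and time coordinate $\frac12\tr$. Let $\theta_\pm\ge0$ be bounded, and let $\Phi=(\psi^1,\psi^2)$ be a pair of zero modes. Now $p,q$ are row vectors, which form the rows of a matrix $\Psi$. By \eqref{dirac} the right side of
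\begin{equation}\label{weier}
dX=-(q^*p\,dz+p^*q\,d\bar z)
\end{equation}
is closed. It defines a $W^{2,r}$ map $X=(t,\hat X):\Sigma\to\R^{3,1}$ with induced metric $\rho\gamma$, where $\rho=e^{-2u}|\det\Psi|^2$, and with $\Delta X=e^{-u}(\theta_+p^*p-\theta_-q^*q)$. Put $n_\pm=|\Phi_\pm|^2$ and $a_\pm=\frac12\theta_\pm n_\pm$. The identity $|\det\Psi|^2+|pq^*|^2=|p|^2|q|^2$ yields
\begin{equation}\label{basic}
\begin{gathered}
N_1^2:=\rho+|\nabla t|^2=n_+n_-,\qquad \Delta t=a_+-a_-,\\
m:=a_++a_-=\sqrt{N_1^2U^2+(\Delta t)^2},\qquad |\nabla X|\le CN_1,\qquad|\Delta X|\le Cm .
\end{gathered}
\end{equation}

Suppose that $t=\tau$, and work where $\rho>0$. The null vectors $e_4-e_3=2p^*p/|\det\Psi|$ and $e_4+e_3=2q^*q/|\det\Psi|$ define a normal frame with expansions $\theta_\pm/\sqrt\rho$. By \eqref{dirac}, the diagonal entries of $d\Psi\,\Psi^{-1}$ are $\partial\log\det\Psi$ and $\db\log\det\Psi$. So this frame has connection form $-*d\beta$, where $\beta=\arg\det\Psi$. Boost by $f=\frac12\log(n_+/n_-)$, so that $e_3\perp\partial_t$. Then $e_3$ is the unit normal of $\hat X$, and we let $A$ be the second fundamental form of $\hat X$. In this frame
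\begin{equation}\label{frame}
\tr A=\sqrt\rho\,H_1,\quad H_1:=\frac m{N_1},\qquad \alpha=-df-*d\beta=\frac{A(\nabla\tau,\cdot)}{\sqrt\rho\,N_1}.
\end{equation}
The last equality comes from differentiating $\langle e_3,\partial_t\rangle=0$. Where $U>0$, \eqref{basic} gives $f=\sinh^{-1}(\delta/(N_1U))-\phi$.

The second fundamental form along $e_4$ is $\sqrt\rho\,N_1^{-1}\nabla^2_{\rho\gamma}\tau$. Hence the Gauss equation reads $\Xi(\rho\gamma,\tau)=\frac14|\vec H|^2-\frac12|\mathring A|^2_{\rho\gamma}$. With $\rho=e^{2v}$, and with products of 1-forms symmetrized, this is
\begin{equation}\label{gauss}
\frac{|\mathring A|^2}{2\rho}=\frac{U^2}4-K+\Delta v+\frac{|\mathring\nabla^2\tau-2(dv\,d\tau)^\circ|^2}{2N_1^2}.
\end{equation}
For symmetric tensors let $[B,B']=\tr B\tr B'-\langle B,B'\rangle$. By \eqref{frame},
\begin{equation}\label{W}
\frac{[A,\gamma]}{\sqrt\rho N_1}=\frac{H_1}{N_1},\qquad
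\frac{[A,d\tau\,d\xi]}{\sqrt\rho N_1}=W(\xi):=\frac{H_1}{N_1}\nabla\tau\cdot\nabla\xi-\alpha(\nabla\xi).
\end{equation}
If $\rho>0$ everywhere, the Codazzi equation of $\hat X$ states that for every smooth vector field $Y$,
\begin{equation}\label{codazzi}
\int\frac{[A,\mathcal L_Y(\rho\gamma+d\tau^2)]}{\sqrt\rho N_1}=0 .
\end{equation}
Equations \eqref{gauss} and \eqref{codazzi} hold weakly for $W^{2,r}$ immersions, by smooth approximation. In particular \eqref{gauss} shows that $\rho\in W^{2,r}_{loc}$ on $\{\rho>0\}$.

The Gauss and Codazzi equations and \eqref{W} also apply to the reference $X_0$, with $\rho=1$. We mark its data with the subscript $0$, so that $H_0=\tr A_0$. Its mean curvature vector is spacelike by \eqref{adm}, and
\begin{equation}\label{ref}
\det A_0=N^2K_{\hat\gamma}=\Xi+\frac{\delta^2}{4N^2},\qquad \cH_0=\int\frac{[A_0,\hat\gamma]}N=\int\big(NH_0-\alpha_0(\nabla\tau)\big).
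\end{equation}

We use the following standard facts on the Weyl problem \cite{Nirenberg,MST}. Along a smooth compact path of positively curved metrics, the convex embeddings can be chosen to vary differentiably, with smooth and uniformly bounded velocities. For a variation $\dot\gamma=2\dot w\gamma$, $\dot\tau$, let $\eta$ and $Y$ be the normal and tangential parts of the velocity. Then $\dot{\hat\gamma}=2\eta A_0+\mathcal L_Y\hat\gamma$, and the total mean curvature has derivative $\int2\eta K_{\hat\gamma}dA_{\hat\gamma}$. With $\xi=\dot\tau-Y\tau$, these relations become
\begin{equation}\label{weyl}
\tfrac12\mathcal L_Y\gamma=\dot w\gamma+d\tau\,d\xi-\eta A_0,\qquad
\dot\cH_0=\int\frac{\eta[A_0,A_0]}N=\int\Big(\frac{H_0\dot w}N+W_0(\dot\tau)\Big).
\end{equation}

\section{Maximizing the Hamiltonian}\label{sec4}

Let $M=\sup_{\cS}\cH$, which is finite by Lemma \ref{round}. We first record a multiplier rule.

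\begin{lemma}\label{mult}
Let $\theta\in\cS$. Let $\mathcal Z\ni0$ be a convex set of variations $\zeta=(\zeta_+,\zeta_-,\zeta_0)\in L^\infty\times L^\infty\times\R$, and let $J'$ be a linear functional. Suppose that $J'(\zeta)\le0$ whenever $\zeta\in\mathcal Z$ and $(\theta_\pm e^{s\zeta_\pm})\in\cS$ for all small $s>0$. Then there are $c_0\ge0$ and a pair $\Phi$ of zero modes, not both zero, with
\[
c_0J'(\zeta)\le\int(a_+\zeta_++a_-\zeta_-)\qquad\text{for all }\zeta\in\mathcal Z .
\]
\end{lemma}

\begin{proof}
If $\|T_\theta\|<1$, take $c_0=1$ and $\Phi=0$. Otherwise consider the Hermitian form $B_\zeta(\psi)=\sum_\pm\int\theta_\pm\zeta_\pm|\psi_\pm|^2$ on zero modes. By first order perturbation theory, $\|T_\theta\|$ decreases in the direction $\zeta$ if $B_\zeta<0$. So the convex set $\{(J'(\zeta),B_\zeta):\zeta\in\mathcal Z\}$ misses the open cone $\{x>0,\ B<0\}$. Separating them gives $c_0J'(\zeta)\le\tr(\Pi B_\zeta)$ with $c_0\geq0$ and $\Pi\ge0$. By Lemma \ref{nonvan}, $\Pi$ has rank at most two.
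\end{proof}

Call $\tau$ \emph{generic} if it is a Morse function and $\delta\ne0$ at its critical points. This condition is conformally invariant and $C^\infty$ dense, and it implies $|\nabla\tau|^{-1}\in L^1$.

\begin{proposition}\label{max}
Let $\Xi(\gamma,\tau)>0$ with $\tau$ generic. For each small $\varepsilon>0$ there are $L\ge\varepsilon^{-1}$, $\theta\in\cS$, and a pair of zero modes with $t=\tau$, such that
\[
0<\rho\le1,\qquad 2\sqrt\Xi\le U\le L,\qquad U=L\ \text{ on }\cA:=\{\rho<1\},\qquad \mu:=L\int(1-\rho)\le\frac{C\varepsilon}{\log L}.
\]
Here $C$ is independent of $\varepsilon$, and $\cH(\theta)\to M$ as $\varepsilon\to0$.
\end{proposition}

\begin{proof}
For small $\kappa>0$ we maximize
\[
J=\cH(\theta)-\kappa\int(\theta_++\theta_-)-\varepsilon\log\log L
\]
over $\theta\in\cS$ and $L\ge\varepsilon^{-1}$, subject to $\theta_\pm\ge\kappa^2$ and $U\le L$. In the first three steps, constants may depend on $\varepsilon$ but not on $\kappa$.

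\emph{Step 1: existence.} Along a maximizing sequence $L\le C$, because $M<\infty$. Since $\theta_\pm\partial_{\theta_\pm}G\le C$, truncating $\theta_\pm$ at $C/\kappa$ does not decrease $J$. Pass to a weak-$*$ limit. It lies in $\cS$ because $D^{-1}:L^\infty\to C^0$ is compact. Wherever the limit has $U>L$, restore $U=L$ by lowering $\theta_-$ if $\delta\ge0$, and $\theta_+$ if $\delta<0$. This respects the lower bound $\kappa^2$.

For $\pm\delta\ge0$, the function $G-|\delta|\log\theta_\pm$ depends on $\theta$ only through $U$, and increases with $U$. So the lowering replaces $G$ by $\min\{G,|\delta|\log\theta_\pm+b(x,L)\}$ for a continuous function $b$. This expression is concave in $\theta$ and agrees with $G$ along the sequence. By weak upper semicontinuity, the lowered limit is a maximizer.

\emph{Step 2: the multipliers.} Apply Lemma \ref{mult}, with $\mathcal Z$ the set of $\zeta$ for which $(\theta_\pm e^{\zeta_\pm},Le^{\zeta_0})$ obeys the side conditions. If $c_0=0$, the choice $\zeta_\pm=\log(\kappa^2/\theta_\pm)$ shows that $\Phi_\pm=0$ wherever $\theta_\pm>\kappa^2$. Then $|D\Phi|\le\kappa^2|\Phi|$, which forces $\Phi=0$. Thus we may take $c_0=1$. Set
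\[
\tilde n_\pm=n_\pm+2\kappa,\qquad\lambda_\pm=\tfrac12(m_*\pm\delta-\theta_\pm\tilde n_\pm).
\]
Localized variations, together with the variation $\zeta=(1,1,1)$, give the following.
\begin{enumerate}
\item[(a)] Where both $\theta_\pm>\kappa^2$ we have $\lambda_+=\lambda_-\ge0$, and both vanish if $U<L$.
\item[(b)] Elsewhere $U^2\le C\kappa$ and $\lambda_\pm\le0$, with $\lambda_\pm=0$ unless $\theta_\pm=\kappa^2$.
\item[(c)] $\int(\lambda_++\lambda_-)\le\varepsilon/\log L$.
\end{enumerate}
In particular $a_\pm\le C$ where $\theta_\pm>\kappa^2$. Since $|D\Phi_\pm|^2=\frac12\theta_\mp a_\mp$, we have $n_\pm\le C\kappa^{-1}\sup m$. Hence $a_\pm\le C\kappa\sup m$ where $\theta_\pm=\kappa^2$. It follows that $m\le C$ and $\lambda_\pm\ge-C\kappa$, and therefore
\begin{equation}\label{dt}
\tfrac12(\theta_+\tilde n_+-\theta_-\tilde n_-)=\Delta t+\kappa(\theta_+-\theta_-)=\delta+O(\kappa).
\end{equation}
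Integration bounds $\int(\theta_+-\theta_-)$, so $\int\theta_\pm\le C$ by Lemma \ref{round}. Thus $\Phi$ is bounded in $W^{1,2}$. Moreover $\Delta t\to\delta$ in every $L^r$, so $\nabla t\to\nabla\tau$ uniformly as $\kappa\to0$.

\emph{Step 3: $\theta$ is bounded along a sequence $\kappa\to0$.} Away from the critical points of $\tau$ we have $n_+n_-\ge c$. There $|D\Phi_\pm|=a_\mp/\sqrt{n_\mp}\le C|\Phi_\pm|$. Elliptic estimates bound $n_\pm$ locally from above, hence also from below, and so $\theta_\pm=2a_\pm/n_\pm\le C$.

Near a critical point suppose $\delta>0$, the other case being symmetric. By \eqref{dt}, $\theta_+\tilde n_+\ge c+\theta_-\tilde n_-$. Hence
\[
4|D\Phi_+|^2=\theta_-^2n_-\le L^2\tilde n_+,\qquad \tilde n_+^{-1}\le C\theta_+ .
\]
So a subsequence of $\Phi_+$ converges locally uniformly to a limit with $|\db p|\le C|p|$ and $|p|^{-2}\in L^1$. This limit has no zero. Indeed if $p(0)=0$, then H\"older continuity gives $\db(p/z)\in L^3$, so $|p|\le C|z|$, contradicting integrability. Therefore $c\le n_+\le C$. This gives $c\le\theta_+\le C$ and $\theta_-\le L^2/\theta_+\le C$.

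\emph{Step 4: the limit $\kappa\to0$.} Attach the subscript $\kappa$ to the objects above. Along a subsequence $L_\kappa\to L$, $\theta_\kappa\to\theta\ge0$ weak-$*$, and $\Phi_\kappa\to\Phi$ uniformly. The limit is a pair of zero modes with $t=\tau$. By \eqref{basic}, $\sqrt{N_1^2U_\kappa^2+\delta^2}$ converges weakly to $m=\sqrt{N_1^2U^2+\delta^2}$. As $N_1>0$ almost everywhere, $U\le L$.

Where $U_\kappa<L_\kappa$, (a) and (b) give $\tilde n_+\tilde n_-\ge N^2$. Thus $U=L$ on $\cA=\{N_1<N\}$. In case (a) we have $\tilde n_+\tilde n_-\le N^2$, so (b) gives $U=0$ on $\{\rho>1\}$. By (c) and Fatou's lemma,
\[
\frac\varepsilon{\log L}\ge\int_\cA(m_*-m)=\int_\cA\frac{L^2(1-\rho)}{m_*+m}\ge cL\int_\cA(1-\rho),
\]
with $c$ independent of $\varepsilon$.

On $\{\rho>1\}$ we have $U=0$ and $N_1>N$, so \eqref{gauss} gives $\Delta v\ge\Xi-C(|\nabla v|+|\nabla v|^2)$. Near a positive maximum, the $C^1$ function $v$ would then be strictly subharmonic, which is impossible. Hence $\rho\le1$. Almost everywhere on $\{\rho=1\}$ both $\nabla v$ and $\Delta v$ vanish, and \eqref{gauss} becomes
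\begin{equation}\label{off}
\tfrac14U^2-\tfrac12|\mathring A|^2=\Xi .
\end{equation}
Thus $U\ge2\sqrt\Xi$ on all of $\Sigma$. So $\theta_\pm$ have positive lower bounds and $\theta\in\cS$. Lemma \ref{round} gives $L|\cA|\le C$, so $\cA\ne\Sigma$ for small $\varepsilon$. The two zero modes are therefore independent, and $\rho>0$ by Lemma \ref{nonvan}.

Finally, concavity gives $\cH(\theta)\ge\limsup\cH(\theta_\kappa)$. For any fixed $\theta'\in\cS$ and small $\varepsilon$, this is at least $\cH(\theta')-\varepsilon\log\log\varepsilon^{-1}$.
\end{proof}

\section{Proof of Nonnegativity}\label{sec5}

Consider the surfaces of Proposition \ref{max} as $\varepsilon\to0$. Constants are now independent of $\varepsilon$. After a constant boost, which changes neither $X$ nor $\cH$, we may assume $\int\theta_+=\int\theta_-\le C$. Note that $|\cA|\le C/L$. Since $e^{|f|}\le C(\theta_++\theta_-)/|\nabla\tau|$, the Cauchy-Schwarz inequality gives
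\begin{equation}\label{exp}
\int e^{|f|/2}\le C .
\end{equation}

\begin{lemma}\label{est}
For every smooth $\omega\ge0$,
\begin{equation}\label{gi}
\int_\cA\omega|\mathring A|^2\le\int_\cA\omega\big(\tfrac12L^2+C\big)+\int_\cA|\Delta\omega| .
\end{equation}
Moreover
\[
\int|A|^2\le CL,\qquad \sup_x\int\frac{|A|}{d(x,\cdot)}\le C\log L,\qquad \int_{\{\rho\le1/2\}}\big(|\nabla\rho|+L^{-1}|\nabla\rho|^2\big)\le C\mu .
\]
\end{lemma}

\begin{proof}
The last term of \eqref{gauss} is at most $|\mathring\nabla^2\tau|^2/N_1^2+2|\nabla v|^2$. Since $\Delta\rho=2\rho(\Delta v+2|\nabla v|^2)$, we get $|\mathring A|^2\le\frac12U^2+\Delta\rho+C$. Also $\Delta\rho=0$ almost everywhere off $\cA$, so $\int_\cA\omega\Delta\rho=\int(\rho-1)\Delta\omega$. This proves \eqref{gi}.

Everywhere $0<\tr A\le CU$. Off $\cA$, equations \eqref{frame}, \eqref{ref}, and \eqref{off} give
\begin{equation}\label{det}
\det A=\det A_0>0,
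\end{equation}
so $|A|\le CU$ there. Taking $\omega=1$ in \eqref{gi} now bounds $\int|A|^2$. Taking $\omega$ to be a cutoff at scale $r\ge1/L$ gives $\int_{\cA\cap B_r}|\mathring A|\le CL|\cA\cap B_{2r}|$. Thus $\int_{B_r}|A|\le C\int_{B_{2r}}U\le Cr$ for $r\geq1/L$.

Next, $|\nabla X|\le C$ and $|\Delta X|\le CL$. By interior estimates, the mean of $|\nabla^2X|^4$ over any ball of radius $1/L$ is at most $CL^4$. Both $|A|$ and $|\nabla\rho|$ are bounded by $C|\nabla^2X|$. The potential estimate follows by using H\"older's inequality on $B_{1/L}(x)$ and summing over dyadic annuli outside it. By Morrey's inequality, $\rho\le3/4$ within distance $c/L$ of $\{\rho\le1/2\}$. The latter set is therefore covered by $CL\mu$ balls of radius $1/L$, which gives the last estimate.
\end{proof}

Call a function \emph{negligible} if it is bounded by a constant times
\[
L(1-\rho)+(1-\rho)|A|+1_\cA|\nabla\tau|^{-1}.
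\]
The integral of a negligible function tends to zero, since $\int(1-\rho)|A|\le C\sqrt\mu$. Define
\[
I=N^{-1}\big([A,A_0]-[A_0,A_0]\big).
\]
The next lemma says that the surfaces $\hat X$ are convex in the limit.

\begin{lemma}\label{convex}
For every smooth $\eta\ge0$ we have $\liminf\int\eta I\ge0$.
\end{lemma}

\begin{proof}
Off $\cA$, the tensors $A$ and $A_0$ are positive definite, so \eqref{det} gives $[A,A_0]\ge2\sqrt{\det A\det A_0}=[A_0,A_0]$. On $\cA$ we use $\tr A\ge\rho L$ and $|\mathring A_0|\le H_0/\sqrt2$ to obtain
\[
[A,A_0]=\tfrac12H_0\tr A-\langle\mathring A,\mathring A_0\rangle\ge H_0\Big(\frac{\rho L}2-\frac L4-\frac{|\mathring A|^2}{2L}\Big).
\]
By \eqref{gi} with $\omega=\eta H_0/N$, it follows that $\int_\cA\eta I\ge-C\mu-C|\cA|$.
\end{proof}

Because of the factor $\rho^{-1/2}$ in \eqref{frame}, these estimates do not control $\alpha$ where $\rho$ is small. The following cancellation is enough.

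\begin{lemma}\label{degen}
For every smooth $\xi$ we have $\int(1-\rho)\alpha(\nabla\xi)\to0$.
\end{lemma}

\begin{proof}
Let $\alpha'=1_{\{\rho>1/4\}}\alpha$, so that $|\alpha'|\le C|A|$. The difference between $(1-\rho)\alpha$ and $\alpha-\alpha'$ is negligible. Since $\Sigma$ is simply connected, $\beta$ is single valued, and $\int\alpha(\nabla\xi)=\int f\Delta\xi$. So it suffices to prove
\begin{equation}\label{goal}
\int\alpha'(\nabla\xi)=\int f\Delta\xi+o(1).
\end{equation}
Let $\ell=\varepsilon^{-1/2}\log L$, so that $\ell\mu\to0$ and $\ell^{-1}\log L\to0$. Let $\chi$ be a smooth cutoff function of $\rho$, equal to $0$ for $\rho\le1/4$ and to $1$ for $\rho\ge1/2$. Define
\[
Z=\ell\chi\,e^{(f+i\beta)/\ell}.
\]
After adding a constant to $\beta$, the mean $b$ of $Z$ is nonnegative, and $b\le C\ell$ by \eqref{exp}. Since $\db(f+i\beta)=-\alpha^{0,1}$,
\[
\db Z=-\ell^{-1}Z\,(\alpha')^{0,1}+\ell e^{(f+i\beta)/\ell}\,\db\chi .
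\]
Split the last term according to whether $f\le\ell$. By Lemma \ref{est} and \eqref{exp}, its $L^1$ norm is at most $C\ell\mu+C\ell e^{-\ell/8}\sqrt L=o(1)$.

On the sphere, $|Z(x)-b|\le C\int|\db Z|/d(x,\cdot)$. The potential estimate of Lemma \ref{est} then gives
\[
\ell^{-1}\int|Z-b||\alpha'|\le C\ell^{-1}\log L\,\|\db Z\|_1=o(1)\|\db Z\|_1 .
\]
Absorbing this term, we conclude that
\begin{equation}\label{Z}
\|\db Z\|_1\le C,\qquad\|Z-b\|_{3/2}\le C,\qquad\big\|\db Z+b\ell^{-1}(\alpha')^{0,1}\big\|_1\to0 .
\end{equation}
By \eqref{exp} and $|\{\chi\ne1\}|\le2\mu/L$, we have $|Z|-\ell-f\to0$ in $L^1$. In particular $b=\ell+O(1)$. Since
\[
0\le|Z|-\operatorname{Re}Z\le C\min\{|Z-b|,\,b^{-1}|Z-b|^2\}\le Cb^{-1/2}|Z-b|^{3/2},
\]
also $\operatorname{Re}Z-\ell-f\to0$ in $L^1$. Now pair the last relation of \eqref{Z} with $\db\xi$ and take real parts. The imaginary part of $Z$ contributes a Jacobian, which integrates to zero. What remains is $\int\alpha'(\nabla\xi)=\int(\operatorname{Re}Z)\Delta\xi+o(1)$, and \eqref{goal} follows.
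\end{proof}

We can now prove the Herglotz formula for the maximizing sequence.

\begin{proposition}\label{herglotz}
Vary the reference as in \eqref{weyl}, keeping $\theta$ fixed up to its conformal rescaling. Then
\[
\dot\cH(\theta)-\dot\cH_0=\int\eta I+o(1).
\]
\end{proposition}

\begin{proof}
Expressed in the fixed metric $\gamma$, the variation changes $N$ at the rate $(\dot w+\nabla\tau\cdot\nabla\dot\tau)/N$ and $\delta$ at the rate $\Delta\dot\tau$. So \eqref{G} gives
\begin{equation}\label{Hdot}
\dot\cH(\theta)=\int\Big(\frac{m_*}{N^2}(\dot w+\nabla\tau\cdot\nabla\dot\tau)-f_*\Delta\dot\tau\Big)=\int\Big(\frac{\rho H_1\dot w}{N_1}+W(\dot\tau)\Big)+o(1).
\end{equation}
For the second equality, use $\int\alpha(\nabla\dot\tau)=\int f\Delta\dot\tau$. The remaining differences are negligible. Indeed $H_1-m_*/N$ and $f-f_*$ are $O(1_\cA|\nabla\tau|^{-1})$, while
\[
\frac\rho{N_1}-\frac1N,\qquad\frac{\sqrt\rho}{N_1}-\frac1N,\qquad|\nabla\tau|\Big(\frac1{N_1}-\frac1N\Big)
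\]
are all $O(1-\rho)$.

By \eqref{weyl},
\[
\tfrac12\mathcal L_Y(\rho\gamma+d\tau^2)=\big(\tfrac12Y\rho+\rho\dot w\big)\gamma-\rho\eta A_0+d\tau\,d\dot\tau-(1-\rho)\,d\tau\,d\xi .
\]
Insert this into \eqref{codazzi}, and use \eqref{W} and \eqref{Hdot}, to find
\[
\dot\cH(\theta)=\int\frac{\sqrt\rho}{N_1}\eta[A,A_0]+\int(1-\rho)W(\xi)-\int\frac{H_1}{2N_1}Y\rho+o(1).
\]
The first integral is $\int\eta[A,A_0]/N+o(1)$. The second tends to zero by Lemma \ref{degen}, since its $H_1$ part is negligible.

For the third, let $s=r+|\nabla\tau|^2$ and
\[
F(x,\rho)=\int_1^\rho\Big(\frac{L^2}s+\frac{\delta^2}{s^2}\Big)^{1/2}dr .
\]
Then $\int H_1Y\rho/N_1=-\int(F\dv Y+\partial_xF(Y))$. The integrand of $F$ and its $x$-derivative are bounded by $C(Ls^{-1/2}+s^{-1})(1+|\nabla\tau|/s)$. Integrating in $r$ shows that $|F|+|\partial_xF|\le CL(1-\rho)+C1_\cA|\nabla\tau|^{-1}$, which is negligible. Subtracting $\dot\cH_0$ in \eqref{weyl} completes the proof.
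\end{proof}

\begin{proof}[Proof of Theorem \ref{bdry} and Theorem \ref{thm1}: Nonnegativity]
By continuity we may assume that $\tau$ is generic. Let $\cE=M-\cH_0$. The scaling variation $(\dot w,\dot\tau)=(1,\tau)$ has $\dot\cH=\cH$ and $\dot\cH_0=\cH_0$. Its normal speed is the support function $h>0$ of $\hat X_0$ about an interior point. Proposition \ref{herglotz} therefore gives $\int hI\to\cE$. If another variation has $|\eta|\le C_0h$, then Lemma \ref{convex} applied to $C_0h\pm\eta$ yields
\begin{equation}\label{key}
\limsup_{\varepsilon\to0}\big|\dot\cH(\theta)-\dot\cH_0\big|\le C_0\cE .
\end{equation}

Let $e^{2w}\gamma$ be unit round. The metrics $e^{2bw}\gamma$ with $0\le b\le1$ all have positive curvature. Consider the path
\[
(\gamma_s,\tau_s)=(e^{2b(s)w}\gamma,s\tau),\qquad 0\le s\le1,
\]
where $b(s)$ decreases smoothly from $b(0)=1$ and vanishes for $s\ge s_0$. For small $s_0$ the whole path satisfies \eqref{adm}, because $\Xi(\gamma,s\tau)\ge\Xi(\gamma,\tau)$. It is generic for $s>0$. By compactness, one constant $C_0$ serves for all $s$.

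Let $\cH_s$ be the Hamiltonian along the path. By \eqref{G}, the first two $s$-derivatives of $\cH_s(\theta)$ are uniformly bounded on pairs with $U\ge c$ and $\int\theta_\pm\le C$. The maximizing sequences satisfy these bounds, uniformly in $s$. Hence $\cE(s)$ is Lipschitz. Using the maximizing sequence at $s$ as a competitor at $s-r$, we obtain from \eqref{key} that
\[
\cE(s-r)\ge\cE(s)-C_0r\cE(s)-o(r).
\]
Thus $\cE'\le C_0\cE$ almost everywhere, and $\cE(1)\le e^{C_0(1-s)}\cE(s)$.

As $s\to0$ we have $\cH_0\to8\pi$, while $\limsup M\le8\pi$ by Lemma \ref{round}. Therefore $\cE(1)\le0$. This is Theorem \ref{bdry}, and with Proposition \ref{witten} it gives $E\ge0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
If $K_\sigma>0$, the pair $(1,0)$ is admissible and $\cH=\int|\vec H|$. This gives the Liu-Yau inequality, and the Brown-York inequality when $k=0$.

Wang and Yau \cite{WY} use Jang's equation on the compact region to reduce their theorem to the following claim, which is the only place where they need an extension. Suppose a compact 3-manifold has $R\ge2|Z|^2-2\dv Z$ for a vector field $Z$, and its boundary sphere has $K>0$ and $H>\langle Z,\nu\rangle$. Then $\int(H-\langle Z,\nu\rangle)\le\int H_0$.

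For harmonic spinors, the Lichnerowicz formula and an integration by parts give
\[
\tfrac12\int_\Omega|\nabla\psi|^2\le\int_\Sigma\Big(\langle D\psi,\psi\rangle-\tfrac12(H-\langle Z,\nu\rangle)|\psi|^2\Big).
\]
As in Proposition \ref{witten}, the pair $\theta_\pm=H-\langle Z,\nu\rangle$ lies in $\cS$. The claim is then Theorem \ref{bdry} with $\tau=0$.
\end{proof}

\section{Proof of Rigidity}\label{sec6}

\begin{proof}[Proof of Theorem \ref{thm1}: Rigidity]
Suppose that $V$ is constant and that $\Omega\subset\R^{3,1}$ has time function $\tau/V$ on $\Sigma$. By homogeneity we may take $V=1$. The spatial projection of $\Sigma$ has positive curvature, so it is the convex embedding of $\hat\gamma$. The frame with $e_3\perp\partial_t$ satisfies $NP=\delta$, and is thus the minimizer in \eqref{ham}. Hence $E=0$ by \eqref{ref}.

Conversely, if $E=0$ then the physical pair $\theta$ maximizes $\cH$ over $\cS$. Apply Lemma \ref{mult} with no side conditions. The choice $\zeta_\pm=-1$ shows that $c_0>0$, so there is a pair of zero modes with $a_\pm=\frac12(m_*\pm\delta)$. By \eqref{basic} it has $t=\tau$ and $\rho=1$. Moreover $A>0$, as in \eqref{det}.

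Undo the conformal change and the substitution of Proposition \ref{witten}. This gives two spinors on $(\Sigma,\sigma)$ whose determinant has modulus $V$. Each has $Q=0$, and each is the unique maximizer of $Q$ with its given positive part. By \eqref{wit}, the Witten extensions of the positive parts agree with these spinors on $\Sigma$ and are $\overline\nabla$-parallel. Regard them as the columns of a matrix $\Psi$ on $\Omega$. Clifford multiplication is trace-free, so $|\det\Psi|$ is constant. Thus $V$ is constant, and we may take $V=1$.

The $\R^{3,1}$-valued 1-form $\omega(Z)=-\Psi^*Z\cdot\Psi$ restricts to $dX$ on $\Sigma$. It satisfies
\[
-\det\omega(Z)=|Z|^2,\qquad(\nabla_{Z'}\omega)(Z)=k(Z',Z)\Psi^*\Psi .
\]
So $\omega$ is closed, and it is locally the differential of an isometric immersion with future unit normal $\Psi^*\Psi$ and second fundamental form $k$. Its spatial part defines a flat Riemannian metric on $\Omega$. Since $\omega(\nu)$ is a boost of $e_3$, the boundary has second fundamental form $A>0$ with respect to the outer normal of this metric.

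The universal cover of $\Omega$ therefore develops isometrically onto a convex subset of $\R^3$. This subset has a compact boundary component, so it is a convex body and the cover is trivial. Hence $\omega$ is exact, and its primitive embeds $(\Omega,g,k)$ as a spacelike graph over that body.
\end{proof}

\section{First Variation of the Energy}\label{sec7}

Let $H,P,\alpha$ be the physical data in the minimizing frame of \eqref{ham}, with $H$ and $P$ divided by $V$. Then $P=P_0=\delta/N$. Put $\varrho=(H_0-H)/N$. By \eqref{weyl} and the first equality in \eqref{Hdot},
\[
8\pi\dot E=\int\Big(\varrho\,(\dot w+\nabla\tau\cdot\nabla\dot\tau)-(\alpha_0-\alpha)(\nabla\dot\tau)\Big)dA_\gamma .
\]
The normalization requires $\int\dot w\,dA_\sigma=0$. So the equations of an optimal conformal embedding are
\begin{equation}\label{EL}
\varrho\,dA_\gamma=c\,dA_\sigma,\qquad\dv(\varrho\,d\tau-\alpha_0+\alpha)=0,
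\end{equation}
for a constant $c$. At a solution, \eqref{ref} gives $8\pi E=\int\varrho\,dA_\gamma=c|\Sigma|_\sigma$. Thus $c\ge0$ by Theorem \ref{thm1}.

\begin{proof}[Proof of Theorem \ref{thm2}]
We adapt the comparison argument of Chen-Wang-Yau \cite{CWY}. First we show that the null expansions $\theta^0$ of $X_0$, in a frame with divergence-free connection form, belong to $\cS$. The two parallel spinors of Minkowski space restrict to zero modes after the substitution of Proposition \ref{witten}. So $1$ is a singular value of $T_{\theta^0}$ of multiplicity at least two, all along the path of Section \ref{sec5}. The set of $s$ for which $\|T_{\theta^0}\|=1$ is closed and contains $0$. At such an $s$ the third singular value is less than $1$ by Lemma \ref{nonvan}, so the set is also open. Hence $\theta^0\in\cS$.

Let $(V',\tau')$ be another normalized admissible pair. Set $R=V'/V$ and $N'=(R^2+|\nabla\tau'|^2)^{1/2}$. Boost the frames of $\Sigma$ and of $X_0$ by the same function $f$, and evaluate the integral in \eqref{ham} for $(V',\tau')$ on both sets of data. By \eqref{EL}, the value for $X_0$ exceeds the value for $\Sigma$ by
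\[
\int\varrho\,\big(NN'\cosh f-\nabla\tau\cdot\nabla\tau'\big)dA_\gamma\ \ge\ c\int R\,dA_\sigma\ \ge\ c|\Sigma|_\sigma .
\]
The two inequalities are those of Cauchy-Schwarz and Jensen. Choose $f$ to minimize the value for $X_0$. By Theorem \ref{bdry} applied to $\theta^0$, this minimum is at most the reference term $\cH_0$ of $(V',\tau')$. Therefore
\[
8\pi E(\Sigma,V',\tau')\ge c|\Sigma|_\sigma=8\pi E(\Sigma,V,\tau).
\]
If $c>0$, equality forces $R=1$ and then $\nabla\tau'=\nabla\tau$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AKY} A. Alaee, M. Khuri, S.-T. Yau, \emph{A quasi-local mass}, Comm. Math. Phys. 405 (2024).
\bibitem{Ammann} B. Ammann, \emph{The smallest Dirac eigenvalue in a spin-conformal class and cmc immersions}, Comm. Anal. Geom. 17 (2009).
\bibitem{BB} C. B\"ar, W. Ballmann, \emph{Boundary value problems for elliptic differential operators of first order}, Surv. Differ. Geom. 17 (2012).
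\bibitem{Bayard} P. Bayard, \emph{On the spinorial representation of spacelike surfaces into 4-dimensional Minkowski space}, arXiv:1212.3543.
\bibitem{BY} J. D. Brown, J. W. York, \emph{Quasilocal energy and conserved charges derived from the gravitational action}, Phys. Rev. D 47 (1993).
\bibitem{CWY} P.-N. Chen, M.-T. Wang, S.-T. Yau, \emph{Minimizing properties of critical points of quasi-local energy}, Comm. Math. Phys. 329 (2014).
\bibitem{Chow} T.-K. A. Chow, \emph{Quasilocal mass and rigidity for spin initial data sets}, arXiv:2612.15231.
\bibitem{DM} A. Dougan, L. Mason, \emph{Quasilocal mass constructions with positive energy}, Phys. Rev. Lett. 67 (1991).
\bibitem{GHHP} G. Gibbons, S. Hawking, G. Horowitz, M. Perry, \emph{Positive mass theorems for black holes}, Comm. Math. Phys. 88 (1983).
\bibitem{Herglotz} G. Herglotz, \emph{\"Uber die Starrheit der Eifl\"achen}, Abh. Math. Sem. Univ. Hamburg 15 (1943).
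\bibitem{HM} O. Hijazi, S. Montiel, \emph{A holographic principle for the existence of parallel spinor fields and an inequality of Shi-Tam type}, arXiv:1502.04859.
\bibitem{HMR} O. Hijazi, S. Montiel, S. Raulot, \emph{On a Liu-Yau type inequality for surfaces}, arXiv:1502.04087.
\bibitem{KL} B. Konopelchenko, G. Landolfi, \emph{Induced surfaces and their integrable dynamics II}, arXiv:math/9810138.
\bibitem{LY} C.-C. M. Liu, S.-T. Yau, \emph{Positivity of quasi-local mass II}, J. Amer. Math. Soc. 19 (2006).
\bibitem{Lott} J. Lott, \emph{A spinorial quasilocal mass}, arXiv:2212.09619.
\bibitem{MST} P. Miao, Y. Shi, L.-F. Tam, \emph{On geometric problems related to Brown-York and Liu-Yau quasilocal mass}, Comm. Math. Phys. 298 (2010).
\bibitem{MY} P. Mondal, S.-T. Yau, \emph{Compact proof of the positivity of quasi-local masses for a class of initial data}, arXiv:2609.17361.
\bibitem{Montiel} S. Montiel, \emph{Compact approach to the positivity of Brown-York mass}, preprint (2022).
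\bibitem{Nadirashvili} N. Nadirashvili, \emph{Berger's isoperimetric problem and minimal immersions of surfaces}, Geom. Funct. Anal. 6 (1996).
\bibitem{Nirenberg} L. Nirenberg, \emph{The Weyl and Minkowski problems in differential geometry in the large}, Comm. Pure Appl. Math. 6 (1953).
\bibitem{Penrose} R. Penrose, \emph{Some unsolved problems in classical general relativity}, Ann. of Math. Stud. 102 (1982).
\bibitem{ST} Y. Shi, L.-F. Tam, \emph{Positive mass theorem and the boundary behaviors of compact manifolds with nonnegative scalar curvature}, J. Differential Geom. 62 (2002).
\bibitem{WY} M.-T. Wang, S.-T. Yau, \emph{Isometric embeddings into the Minkowski space and new quasi-local mass}, Comm. Math. Phys. 288 (2009).
\bibitem{Witten} E. Witten, \emph{A new proof of the positive energy theorem}, Comm. Math. Phys. 80 (1981).
\end{thebibliography}
\end{document}
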